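\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\NLo}{NL^{\mathrm{ord}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\im}{Im}

\title[Picard rank jumps at ordinary primes]{Picard rank jumps at ordinary primes for products of elliptic curves}
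\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ and $E'$ be elliptic curves over a number field. Charles proved that their reductions are isogenous at infinitely many primes, but his argument allows all of these primes to be supersingular. We prove that infinitely many of them are ordinary as soon as the fields of moduli of the two isogeny classes share a subfield which is not of dihedral type, such as a totally real cubic field or an $S_n$-field with $n\geq 4$. We obtain the same conclusion over any number field, including $\Q$, under a condition at the common primes of multiplicative reduction. The proof replaces heights by a reciprocity law and by an independence theorem for values of modular polynomials.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E$ and $E'$ be elliptic curves over a number field $K\subset\Qbar\subset\C$, with $j$-invariants $j$ and $j'$. In this paper, \emph{isogenous} means isogenous over an algebraic closure. Let $NL$ be the set of finite places of $K$ at which $E$ and $E'$ have good and isogenous reductions. If $E$ and $E'$ are not isogenous, these are the places where the geometric Picard rank of $E\times E'$, or of its Kummer surface, goes up. According to the type of the reduction, we have a partition
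\[
NL=\NLo\sqcup NL^{\mathrm{ss}}.
\]
The rank goes up by $2$ at the ordinary places and by $4$ at the supersingular ones.

Following a function field result of Chai--Oort \cite{CO}, Charles \cite{Cha} showed that $NL$ is infinite. His strategy was extended to K3 surfaces by Shankar--Shankar--Tang--Tayou \cite{SSTT} and by Tayou \cite{Tay}, and lower bounds for the counting function of $NL$ have recently been obtained in \cite{LB}. These results are arithmetic analogues of the density of Noether--Lefschetz loci.

The true analogue of a Noether--Lefschetz point is a place in $\NLo$. For a general pair over $\Q$ one expects about $\sqrt{x}/\log x$ primes up to $x$ in $\NLo$, against about $\log\log x$ in $NL^{\mathrm{ss}}$, see \cite{FM}. However, the proofs above show that certain large intersection numbers have new prime factors, and they cannot tell which kind of prime has been found. The same ambiguity is the reason why the results on Frobenius fields in \cite[Corollary 1.2]{Cha} and \cite[Theorem 1.1]{Wan} take the form of an alternative. The purpose of this paper is to produce ordinary places.

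Let $k(E)$ be the field of moduli of the isogeny class of $E$, that is, the fixed field of the group of $\sigma\in\Gal(\Qbar/\Q)$ for which $E^\sigma$ is isogenous to $E$. It equals $\Q(j)$ unless two distinct conjugates of $j$ belong to isogenous curves. We say that a real representation of $\Gal(\Qbar/\Q)$ with finite image is \emph{of dihedral type} if each irreducible constituent either has dimension one, or has dimension two and sends complex conjugation to a reflection. A number field $k$ is of dihedral type if the permutation representation on $\Hom(k,\Qbar)$ is. This is a strong restriction: such a field lies in a compositum of ring class fields of imaginary quadratic fields, by \cite[Theorem 9.18]{Cox}.

\begin{theorem}\label{t:main}
Let $E$ and $E'$ be elliptic curves over a number field. If $k(E)\cap k(E')$ is not of dihedral type, then $\NLo$ is infinite.
\end{theorem}

Some hypothesis is needed, since $\NLo$ is empty when $E$ and $E'$ have complex multiplication (CM) by different fields. Theorem \ref{t:main} makes no assumption on reduction types or on Galois images, and it does not presuppose that $\NLo$ is non-empty. It follows from the more precise Theorem \ref{t:general}. Here is a concrete case.

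\begin{corollary}\label{c:fields}
Let $K\neq\Q$ be a number field such that either
\begin{enumerate}
\item $K$ is totally real and is not a compositum of quadratic fields, or
\item the Galois group of the normal closure of $K$ is not metabelian, for example it is $S_n$ with $n\geq4$.
\end{enumerate}
Let $E,E'$ be elliptic curves over $K$, neither of which is isogenous to its conjugate under an embedding of $K$ other than the identity. Then $E$ and $E'$ have isogenous ordinary reductions at infinitely many places.
\end{corollary}

\subsection{Curves with bad reduction}
Multiplicative reduction gives a second source of ordinary places. Put
\begin{equation}\label{e:kappa}
\kappa(E,E')=\prod_{v}(Nv)^{\ord_v j-\ord_v j'}\in\Q_{>0},
\end{equation}
where $v$ runs over the finite places of $K$ at which both $j$ and $j'$ have a pole.

\begin{theorem}\label{t:bad}
If $\kappa(E,E')\neq1$, then $\NLo$ is infinite. In particular, this holds for elliptic curves over $\Q$ if there is a prime $p$ such that $\ord_pj$ and $\ord_pj'$ are negative and distinct.
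\end{theorem}

One expects $\NLo$ to be infinite for all pairs without CM, and we do not prove this. For instance, our method gives nothing for a pair over $\Q$ with $\kappa(E,E')=1$.

\subsection{Values of modular polynomials}
The proof of Theorem \ref{t:main} relies on the following result on the modular polynomials $\Phi_m$, whose definition is recalled in Section \ref{s:div}. Call two pairs of complex elliptic curves \emph{equivalent} if one is obtained from the other by isogenies, by exchanging the two curves, and by applying complex conjugation to both.

\begin{theorem}\label{t:indep}
For $1\leq i\leq r$, let $E_i$ and $E_i'$ be non-isogenous elliptic curves over $\Qbar$ without CM. Let $n_1,\dots,n_r$ be integers with sum zero, and assume that
\[
\prod_{i=1}^r\bigl|\Phi_m\bigl(j(E_i),j(E_i')\bigr)\bigr|^{n_i}=1\qquad\text{for all }m\geq1.
\]
Then the sum of the $n_i$ over each equivalence class of pairs $(E_i,E_i')$ is zero.
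\end{theorem}

\subsection{Strategy of the proof}
The idea of finding primes of a prescribed kind through a reciprocity law is due to Elkies \cite{Elk}, who used a quadratic character that is trivial at ordinary primes. We need a character that is essentially trivial at supersingular primes. For a subgroup $C\subset E$ of prime order $\ell$, we take the quotient $\psi_C$ of the two isogeny characters, in the sense of Mazur \cite{Maz}, on $C$ and on $E[\ell]/C$. We then apply Artin reciprocity to $\psi_C$ and to the number $\Phi_m(j(E/C),j')$.

Supersingular places contribute roots of unity of bounded order. A place of $\NLo$ contributes a power of $\pi/\bar\pi$, where $\pi$ is a Frobenius eigenvalue. The main observation is that the places above $\ell$ contribute a twisted form of Kronecker's congruence: the reduction of an algebraic number $\rho_m(\sigma)$ which depends on $\ell$ only through a Frobenius element $\sigma$. If $\NLo$ is finite, a Kummer theoretic argument, of the kind used for the support problem in \cite{CS}, gives $|\rho_m(\sigma)|=1$ for all $m$ and $\sigma$. Theorem \ref{t:indep} turns this into a condition on fields of moduli.

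To prove Theorem \ref{t:indep}, we use the comparison of Green functions due to Ehlen--Sankaran \cite{ES}. It shows that under the hypothesis of the theorem, the generating series of Kudla's Green functions \cite{Kud} is modular by itself. This series is an Eichler integral of a theta function, as in the work of Zwegers \cite{Zwe}, so its period integrals vanish at every cusp. Averaging over cusps and using Weil's bound for Kloosterman sums, we obtain identities between the values of certain irrational quadratic forms. Schneider's theorem and Hilbert irreducibility show that such identities come from isogenies.

\subsection{Organization of the paper}
Section \ref{s:div} introduces the special divisors and proves a counting lemma. Section \ref{s:mod} contains the modularity statement. In Section \ref{s:main} we state the reciprocity law and deduce Theorems \ref{t:main} and \ref{t:bad} from it and from Theorem \ref{t:indep}. The reciprocity law is proved in Section \ref{s:local}, and Theorem \ref{t:indep} in Section \ref{s:indep}. Section \ref{s:app} gives the applications, including one to K3 surfaces.

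\section{The product of two modular curves: special divisors}\label{s:div}

We write $\Gamma=\mathrm{SL}_2(\Z)$, $e(x)=e^{2\pi ix}$ and $s(m)=\sum_{d\mid m}d$.

\subsection{Modular polynomials}
For $m\geq1$, let $\Phi_m\in\Z[X,Y]$ be the polynomial such that
\begin{equation}\label{e:Phi}
\Phi_m(j(A),Y)=\prod_{C\subset A,\ |C|=m}\bigl(j(A/C)-Y\bigr)
\end{equation}
for every elliptic curve $A$ in characteristic zero. The product is over all $s(m)$ subgroups of order $m$, cyclic or not. Its zero locus is the $m$-th special divisor of $Y(1)^2=\A^2$.

\subsection{The quadratic lattice}
Let $M=M_2(\Z)$ with the quadratic form $Q=\det$. This lattice is even, unimodular and of signature $(2,2)$. For $z,z'\in\C$ and $v=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, put
\[
l_{z,z'}(v)=az'+b-z(cz'+d).
\]
A point $P=(z,z')\in\HH^2$ defines two positive semi-definite forms of rank two,
\[
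R^-_P(v)=\frac{|l_{z,z'}(v)|^2}{4\im z\im z'},\qquad R^+_P(v)=\frac{|l_{\bar z,z'}(v)|^2}{4\im z\im z'},
\]
with $R_P^+-R_P^-=Q$. The form $\|v\|_P^2=R_P^+(v)+R_P^-(v)$ is positive definite, and its discriminant does not depend on $P$. We drop the subscript when $P$ is fixed.

We call $P$ \emph{admissible} if $j(z)$ and $j(z')$ are algebraic and are the invariants of non-isogenous curves without CM. Then $R^-(v)>0$ for all non-zero $v\in M$, and $z,z'$ are transcendental by Schneider's theorem \cite{Sch}.

\begin{lemma}\label{l:count}
Let $P$ be admissible and let $\epsilon>0$. For $A,B\geq0$ and $X\geq1$, we have
\begin{enumerate}
\item $\#\{v\in M: R^+(v)\leq A,\ R^-(v)\leq B\}\ll(1+A)(1+B)$;
\item $\sum_{0<\|v\|^2\leq X}\log^+\bigl(1/R^-(v)\bigr)\ll X^{1+\epsilon}$.
\end{enumerate}
The implied constants depend only on $P$ and $\epsilon$.
\end{lemma}

\begin{proof}
The region in (1) is a product of two discs, so (1) is a volume estimate. For (2) we argue as in the lattice counts of \cite{SSTT} and \cite[Section 5]{Tay}. We first claim that
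\begin{equation}\label{e:liouville}
\log^+\bigl(1/R^-(v)\bigr)\ll\|v\|^{2+\epsilon}\qquad(v\in M,\ v\neq0).
\end{equation}
If $Q(v)\leq0$, then $R^-(v)\geq\|v\|^2/2$ and this is clear. Suppose that $m=Q(v)>0$ and $R^-(v)\leq1$. We have $R^-(v)=m|vz'-z|^2/(4\im z\im vz')$. Hence $vz'$ lies in a fixed compact neighbourhood of $z$, and $|j(vz')-j(z)|^2\ll R^-(v)$. The number $j(vz')-j(z)$ is non-zero and algebraic of degree $O(s(m))$. Its Weil height is $O(\log 2m)$, by Faltings' bound for the variation of the height under isogeny and \cite[Proposition 2.1]{Sil}. Since $m\leq\|v\|^2$, Liouville's inequality gives \eqref{e:liouville}.

Let $N(T)$ be the number of $v$ with $0<\|v\|^2\leq X$ and $R^-(v)\leq e^{-T}$. By (1), $N(T)\ll X$ for $T\geq 0$. Let $T\geq 3$. Applying \eqref{e:liouville} to differences, we see that the vectors counted by $N(T)$, together with $0$, are at mutual distance $\gg T^{1/(2+\epsilon)}$. They lie within distance $1$ of the plane $R^-=0$. Thus $N(T)\ll XT^{-2/(2+\epsilon)}$, and $N(T)=0$ unless $T\ll X^{1+\epsilon/2}$. The sum in (2) is $\int_0^\infty N(T)\,dT\ll X^{1+\epsilon}$.
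\end{proof}

\section{Green functions and modularity}\label{s:mod}

\subsection{Theta functions and Borcherds products}
For $P\in\HH^2$ and $\tau_1,\tau_2\in\HH$, put
\[
\theta_P(\tau_1,\tau_2)=\sum_{v\in M}e\bigl(\tau_1R_P^+(v)-\bar\tau_2R_P^-(v)\bigr).
\]
Poisson summation gives, for $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$,
\begin{equation}\label{e:theta}
\theta_P(\gamma\tau_1,\gamma\tau_2)=(c\tau_1+d)(c\bar\tau_2+d)\,\theta_P(\tau_1,\tau_2).
\end{equation}
Write $\tau=x+iy$, $q=e(\tau)$ and $d\mu=y^{-2}dx\wedge dy$. The function $\Theta_P(\tau)=y\,\theta_P(\tau,\tau)$ is $\Gamma$-invariant.

Let $T_m$ be the Hecke operator on functions which sums over the $s(m)$ points of the Hecke correspondence. Let $J_1=j-744$ and $J_m=T_mJ_1=q^{-m}+O(q)$. Let $\mathcal F_T$ be the standard fundamental domain truncated at height $T$. If $P=(z,z')$ does not lie on the $m$-th special divisor, then
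\begin{equation}\label{e:borcherds}
\lim_{T\to\infty}\int_{\mathcal F_T}J_m\,\Theta_P\,d\mu=-4\log\bigl|\Phi_m(j(z),j(z'))\bigr|+C_m,
\end{equation}
where $C_m$ does not depend on $P$. This is \cite[Theorem 13.3]{Bor} for the lattice $M$. Indeed, the Borcherds product of $J_m$ has weight zero, and its logarithm near the cusp is
\[
-2\pi i\,s(m)z'-\sum_{n\geq1}\frac1n(T_nJ_m)(z)\,e(nz').
\]
For $m=1$ this is the well-known expansion of $\log(j(z')-j(z))$. The general case follows by applying $T_m$ in the variable $z$, since the Hecke operators commute.

\subsection{The generating series}\label{ss:series}
Let $\xi=\sum_in_i[P_i]$ be a finite combination of admissible points with $\sum_in_i=0$. We write $P_i=(z_i,z_i')$, $R_i^\pm=R^\pm_{P_i}$ and
\[
\Phi_m(\xi)=\prod_i\Phi_m\bigl(j(z_i),j(z_i')\bigr)^{n_i}.
\]
Let $\mathcal E(t)=\int_t^\infty e^{-u}\,du/u$. It satisfies $\mathcal E(t)\leq e^{-t}\log(1+1/t)$. The generating series of Kudla's Green functions at $\xi$ is
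\[
H(\tau)=\sum_in_i\sum_{v\neq0}\mathcal E\bigl(4\pi yR_i^-(v)\bigr)\,q^{Q(v)}.
\]
By Lemma \ref{l:count}, it converges absolutely and locally uniformly on $\HH$, and so do its derivatives. The following proposition is a case of the main theorem of \cite{ES}. We include a proof in our normalization.

\begin{proposition}\label{p:mod}
There is a constant $b_0$ such that
\[
G(\tau)=H(\tau)+b_0+4\sum_{m\geq1}\log|\Phi_m(\xi)|\,q^m
\]
satisfies $G(\gamma\tau)=(c\tau+d)^2G(\tau)$ for all $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
Let $f=\sum_in_i\Theta_{P_i}$. The terms with $v=0$ cancel in $f$, and termwise differentiation gives $d(H\,d\tau)=f\,d\mu$.

Let $\chi(y)$ be a smooth function equal to $0$ for $y\leq2$ and to $1$ for $y\geq3$. The translates of $\chi H\,d\tau$ add up to a smooth $\Gamma$-invariant $(1,0)$-form $\eta_1$. The invariant form $f\,d\mu-d\eta_1$ vanishes for $y\geq3$, so it defines a smooth $(1,1)$-form on the compact modular curve $X(3)$. Since $H^1(X(3),\Omega^1(\mathrm{cusps}))=0$, this form equals $\bar\partial\eta_0$ for a smooth section $\eta_0$ of $\Omega^1(\mathrm{cusps})$. After averaging, we may assume that $\eta_0$ is $\Gamma$-invariant. Write $\eta_0+\eta_1=G\,d\tau$. Then $G$ transforms with weight $2$, and $G-H$ is holomorphic, periodic and bounded as $y\to\infty$. Thus $G-H=\sum_{m\geq0}b_mq^m$.

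Let $m\geq1$ and write $J_m=\sum_kc_m(k)q^k$. By Stokes' formula,
\[
-\int_{\mathcal F_T}J_mf\,d\mu=\int_0^1(J_mG)(x+iT)\,dx=b_m+\sum_in_i\sum_{v\neq0}c_m(-Q(v))\,\mathcal E\bigl(4\pi TR_i^-(v)\bigr).
\]
The last series converges absolutely, and each of its terms decreases to $0$ in absolute value as $T\to\infty$. By \eqref{e:borcherds}, we get $b_m=4\log|\Phi_m(\xi)|$.
\end{proof}

\section{The reciprocity law and proof of the main theorems}\label{s:main}

\subsection{The general statement}
Replacing $K$ by a finite extension does not affect the finiteness of $\NLo$, and it raises $\kappa(E,E')$ to a positive power. We therefore assume from now on that $K/\Q$ is Galois with group $\mathcal G$, and that $E$ and $E'$ have good or split multiplicative reduction at every finite place.

Let $\Sigma=\Hom(k(E),\Qbar)$ be the set of isogeny classes of conjugates of $E$, and define $\Sigma'$ in the same way for $E'$. Consider the $\mathcal G$-equivariant map
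\[
\Pi=\sum_{\tau\in\mathcal G}e_{[E^\tau]}\otimes e^*_{[E'^\tau]}\colon\R^{\Sigma'}\longrightarrow\R^{\Sigma},
\]
and let $W(E,E')$ be its image. This representation does not depend on the choice of $K$.

\begin{theorem}\label{t:general}
If $\NLo$ is finite, then $\kappa(E,E')=1$ and $W(E,E')$ is of dihedral type.
\end{theorem}

Theorem \ref{t:bad} is contained in this statement. So is Theorem \ref{t:main}. Indeed, let $k_0=k(E)\cap k(E')$. Both $\Sigma$ and $\Sigma'$ map onto $\Hom(k_0,\Qbar)$, and $\Pi$ sends the indicator function of a fibre to a positive multiple of the indicator function of the corresponding fibre. Hence $W(E,E')$ contains the permutation representation of $k_0$.

\subsection{The reciprocity law}
Suppose that no conjugate of $E$ is isogenous to $E'$. For $\sigma\in\mathcal G$ and $m\geq1$, define
\begin{equation}\label{e:rho}
\rho_m(\sigma)=\prod_{\tau\in\mathcal G}\frac{\Phi_m(\sigma\tau j,\ \tau j')}{\Phi_m(\tau j,\ \sigma\tau j')}\in K^\times.
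\end{equation}
This number is fixed by $\sigma$. If $E$ has good reduction at $v$, let $\pi_v,\bar\pi_v$ be the Frobenius eigenvalues at $v$ and put $u_v=\pi_v/\bar\pi_v$.

\begin{proposition}\label{p:recip}
Assume that no conjugate of $E$ is isogenous to $E'$, and fix $m\geq1$. Let $\ell$ be a sufficiently large prime, let $\fL$ be a place of $\Qbar$ above $\ell$, and let $\sigma\in\mathcal G$ be its arithmetic Frobenius element. Then
\[
\bigl(\rho_m(\sigma)\,\kappa(E,E')^{-s(m)}\bigr)^{12}\equiv\prod_{v\in\NLo,\ v\nmid\ell}u_v^{a_v}\pmod{\fL}
\]
for some integers $a_v$, almost all of which are zero.
\end{proposition}

The proof is given in Section \ref{s:local}. The next lemma extracts an archimedean statement from these congruences.

\begin{lemma}\label{l:kummer}
Let $\sigma\in\mathcal G$ have fixed field $F$, and let $x\in F^\times$. Let $u_1,\dots,u_r\in K^\times$ satisfy $|u_i|=1$ and $\sigma(u_i)=u_i^{\pm1}$. Assume that, for all but finitely many primes of $K$ with Frobenius element $\sigma$, the reduction of $x$ lies in the group generated by the reductions of the $u_i$. Then $|x|=1$.
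\end{lemma}

\begin{proof}
Suppose that $|x|\neq1$. Let $U\subset F^\times$ be generated by those $u_i$ which are fixed by $\sigma$. The group $\Delta$ of elements of $F^\times$ having a positive power in $\langle x,U\rangle$ is finitely generated, and $x$ has infinite order in $\Delta/U$. Hence $x\notin U\cdot F^{\times n}$ for every large prime $n$. Fix such an $n$ which is odd, unramified in $K$ and larger than $[K:\Q]$.

Since $[F(\mu_n):F]$ is prime to $n$, we also have $x\notin U\cdot F(\mu_n)^{\times n}$. By Kummer theory, $F_1=F(\mu_n,U^{1/n})$ is strictly smaller than $F_2=F_1(x^{1/n})$. The extension $F(\mu_n)/F$ is totally ramified above $n$, and $[F_2:F(\mu_n)]$ is a power of $n$. Therefore $F_2\cap K=F$. So there is an automorphism of $KF_2$ which restricts to $\sigma$ on $K$, is trivial on $F_1$, and moves $x^{1/n}$. By Chebotarev's theorem, it is the Frobenius element of places $\fL$ above infinitely many primes $\ell$.

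For such a place, with $\ell$ large, we have $\ell\equiv1\pmod n$. The elements of $U$ reduce to $n$-th powers in $\F_\ell$, and $x$ reduces to an element of $\F_\ell$ which is not an $n$-th power. If $\sigma(u_i)=u_i^{-1}$, then the reduction of $u_i$ has order dividing $\ell+1$, so it is an $n$-th power in $\F_{\ell^2}$. The hypothesis now shows that $x$ is an $n$-th power in $\F_{\ell^2}$. As $n$ is odd, it is one in $\F_\ell$, a contradiction.
\end{proof}

\subsection{Conjugate curves}
The case excluded from Proposition \ref{p:recip} can be treated directly.

\begin{lemma}\label{l:conj}
If $E$ has no CM and $E'$ is isogenous to $E^\sigma$ for some $\sigma\in\mathcal G$, then $\NLo$ is infinite.
\end{lemma}

\begin{proof}
At a good unramified prime with Frobenius element $\sigma$, we have $\sigma j\equiv j^\ell$, where $\ell$ is the residue characteristic. So the reductions of $E$ and $E'$ are isogenous there. It remains to show that $E$ is ordinary at infinitely many of these primes.

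Let $n=[K:\Q]$ and let $r\colon\Gal(\Qbar/K)\to\mathrm{PGL}_2(\Q_2)$ be the adjoint of the $2$-adic Tate module of $E$. If $g\in\Gal(\Qbar/\Q)$ is a Frobenius element at an odd unramified place where $E$ is supersingular, then $r(g^{12n})=1$. By Chebotarev's theorem, it is enough to find one lift $g$ of $\sigma$ with $r(g^{12n})\neq1$, since this condition is open.

Let $g_0$ be a lift of $\sigma$, and assume that $r(g_0^{12n})=1$. Let $\tilde r$ be the representation of $\Gal(\Qbar/\Q)$ induced from $r$, and let $\mathfrak g$ be the Lie algebra of its image. By Serre's open image theorem \cite{Ser72}, $\mathfrak g$ is a subalgebra of $\mathfrak{sl}_2^{\,n}$ which surjects onto each factor. Hence it is a sum of ideals isomorphic to $\mathfrak{sl}_2$. The differential $dr$ is an isomorphism on one of them, say $\mathfrak g_1$, and vanishes on the others. Let $k\geq1$ be minimal such that $\Ad(g_0)^k$ preserves $\mathfrak g_1$. Every automorphism of $\mathfrak{sl}_2$ has a non-zero fixed vector, so we can choose $X_1\neq0$ in $\mathfrak g_1$ fixed by $\Ad(g_0)^k$. Then $X=\sum_{0\leq i<k}\Ad(g_0)^iX_1$ is fixed by $\Ad(g_0)$, and $dr(X)\neq0$. For small $t\neq0$, choose $h\in\Gal(\Qbar/K)$ with $\tilde r(h)=\exp(tX)$. Then $\tilde r(h)$ commutes with $\tilde r(g_0)$, so $r((g_0h)^{12n})=r(h)^{12n}\neq1$.
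\end{proof}

\subsection{Proof of the main theorems}
We now assume Proposition \ref{p:recip} and Theorem \ref{t:indep}.

\begin{proof}[Proof of Theorem \ref{t:general}]
Suppose first that one of the curves has CM. Its conjugates are all isogenous and its $j$-invariant is integral, so $W(E,E')$ is the trivial representation and $\kappa(E,E')=1$. We may thus assume that neither curve has CM. By Lemma \ref{l:conj}, no conjugate of $E$ is isogenous to a conjugate of $E'$.

Since $\NLo$ is finite, we may enlarge $K$ so that it contains the imaginary quadratic fields $\Q(\pi_v)$ for $v\in\NLo$. For these places, $u_v\in K$ has absolute value $1$ and $\sigma(u_v)=u_v^{\pm1}$ for all $\sigma\in\mathcal G$. Proposition \ref{p:recip} and Lemma \ref{l:kummer} give
\[
|\rho_m(\sigma)|=\kappa(E,E')^{s(m)}\qquad(m\geq1,\ \sigma\in\mathcal G).
\]
Taking $\sigma=1$, we find $\kappa(E,E')=1$. Hence $|\rho_m(\sigma)|=1$ for all $m$ and $\sigma$.

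Fix $\sigma$ and apply Theorem \ref{t:indep} to the cycle
\[
\sum_{\tau\in\mathcal G}\Bigl([E^{\sigma\tau},E'^{\tau}]-[E^{\tau},E'^{\sigma\tau}]\Bigr).
\]
Its image in $\R^{\Sigma\times\Sigma'}=\Hom(\R^{\Sigma'},\R^\Sigma)$ is $(\sigma-\sigma^{-1})\Pi$. Let $\iota\in\mathcal G$ be complex conjugation. An exchange of the two curves never relates two pairs of this cycle, so the equivalence classes are the orbits of $\iota$ on $\Sigma\times\Sigma'$. Theorem \ref{t:indep} therefore says that $(\sigma-\sigma^{-1})\Pi+\iota(\sigma-\sigma^{-1})\Pi\iota=0$. Since $\Pi$ is equivariant, we obtain
\begin{equation}\label{e:anti}
\iota(\sigma-\sigma^{-1})\iota=-(\sigma-\sigma^{-1})\quad\text{on }W(E,E'),\qquad\text{for all }\sigma\in\mathcal G.
\end{equation}

Let $V$ be an irreducible constituent of $W(E,E')$, equipped with an invariant inner product. The image $A$ of $\R[\mathcal G]$ in $\mathrm{End}(V)$ is a matrix algebra of some size $d$ over $\R$, $\C$ or the quaternions. The elements $\sigma-\sigma^{-1}$ span the Lie algebra $\mathfrak k$ of skew-adjoint elements of $A$, which is $\mathfrak{so}(d)$, $\mathfrak u(d)$ or $\mathfrak{sp}(d)$ respectively. By \eqref{e:anti}, $-1$ is an automorphism of $\mathfrak k$, so $\mathfrak k$ is abelian. Thus $A$ is $\R$, $M_2(\R)$ or $\C$. The case $A=\C$ contradicts \eqref{e:anti}, because then $A$ is commutative and $\mathfrak k\neq0$. If $A=\R$, then $\dim V=1$. If $A=M_2(\R)$, then $\dim V=2$ and $\iota$ anticommutes with $\mathfrak{so}(2)$, so it is a reflection.
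\end{proof}

\section{The local contributions to the reciprocity law}\label{s:local}

In this section we prove Proposition \ref{p:recip}. We take $\ell\geq5$ to be unramified in $K$ and such that:
\begin{enumerate}
\item $E$ and $E'$ have good reduction at all places above $\ell$;
\item the numbers $\Phi_m(\tau j,\tau'j')$, for $\tau,\tau'\in\mathcal G$, are units at all places above $\ell$;
\item $\ell>m\max\bigl(\ord_vj/\ord_vj',\ \ord_vj'/\ord_vj\bigr)$ at every common pole $v$ of $j$ and $j'$.
\end{enumerate}

Let $\mathcal P$ be the set of the $\ell+1$ subgroups of order $\ell$ of $E(\Qbar)$. For $C\in\mathcal P$, the absolute Galois group of its field of definition $K(C)$ acts on $C$ and on $E[\ell]/C$ by characters $\chi_C$ and $\chi'_C$. Their product is the cyclotomic character $\omega$, with values in $\F_\ell^\times$. We set
\[
\psi_C=\chi_C/\chi_C',\qquad g_C=\Phi_m\bigl(j(E/C),j'\bigr)\in K(C)^\times.
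\]
For a place $v$ of $K$ with decomposition group $D_v$, put
\[
\beta_v=\prod_{C\in D_v\backslash\mathcal P}\psi_C\bigl(\rec_{K_v(C)}(g_C)\bigr)\in\F_\ell^\times.
\]
Here $\rec$ is the local Artin map, normalized so that uniformizers go to arithmetic Frobenius elements. Artin reciprocity, applied to one field $K(C)$ for each Galois orbit in $\mathcal P$, shows that $\beta_v=1$ for almost all $v$ and that
\begin{equation}\label{e:artin}
\prod_v\beta_v=1.
\end{equation}
If $v$ is archimedean, then $\beta_v=\pm1$. We now compute the other factors. The valuation $\ord_v$ is normalized on $K_v$ and extended to its algebraic closure.

\subsection{Places of good reduction}

\begin{lemma}\label{l:good}
Let $v\nmid\ell$ be a place of good reduction for $E$. Then $\beta_v$ is a power of $u_v$ modulo $\fL$. If $v\notin\NLo$, then $\beta_v^{12}=1$.
\end{lemma}

\begin{proof}
Let $\phi$ be the Frobenius at $v$ acting on $E[\ell]$, and let $f_C$ be the length of the orbit of $C$ under $\phi$. As $E[\ell]$ is unramified at $v$, we have
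\[
\beta_v=\prod_{C\in D_v\backslash\mathcal P}\psi_C(\phi^{f_C})^{\ord_vg_C},\qquad\psi_C(\phi^{f_C})\equiv u_v^{\pm f_C}\pmod\fL.
\]
This proves the first assertion. If $E$ is supersingular at $v$, then $u_v$ is a root of unity of degree at most $2$, so $u_v^{12}=1$. If $E'$ has good reduction at $v$ and $v\notin NL$, then every $g_C$ is a unit by \eqref{e:Phi}, so $\beta_v=1$.

It remains to consider the case where $E'$ has multiplicative reduction. By \eqref{e:Phi}, $\ord_vg_C=s(m)\ord_vj'$ does not depend on $C$. So it suffices to show that $\prod_C\psi_C(\phi^{f_C})=1$. If $f_C>1$, then $\phi^{f_C}$ has the same eigenvalue on the distinct lines $C$ and $\phi C$. It is then a scalar, and the factor is $1$. The lines fixed by $\phi$ also contribute $1$, unless $\phi$ has two distinct eigenvalues in $\F_\ell$. In that case there are two fixed lines, and their factors are inverse to each other.
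\end{proof}

\subsection{Places of bad reduction}

\begin{lemma}\label{l:bad}
Let $v$ be a place of multiplicative reduction for $E$. Then $\beta_v=1$ if $E'$ has good reduction at $v$, and $\beta_v=(Nv)^{s(m)(\ord_vj-\ord_vj')}$ otherwise.
\end{lemma}

\begin{proof}
By Tate's uniformization, $E[\ell]$ is an extension of $\Z/\ell$ by $C_0=\mu_\ell$ over $K_v$. So $\psi_{C_0}=\omega$, and $\psi_C=\omega^{-1}$ on the Galois group of $K_v(C)$ for $C\neq C_0$. The Artin map is compatible with norms, hence
\begin{equation}\label{e:beta}
\beta_v=\omega\Bigl(\rec_{K_v}\Bigl(g_{C_0}\Big/\prod_{C\neq C_0}g_C\Bigr)\Bigr),
\end{equation}
where the product is over all $\ell$ subgroups $C\neq C_0$. Since $\omega$ is unramified at $v$, we get $\beta_v=(Nv)^{k}$ with $k=\ord_vg_{C_0}-\sum_{C\neq C_0}\ord_vg_C$.

Put $a=-\ord_vj$ and $a'=\max(0,-\ord_vj')$. Let $A$ be a Tate curve with $-\ord_vj(A)=t$. For each factorization $m=d_1d_2$, there are $d_2$ subgroups of order $m$ for which the $j$-invariant of the quotient has valuation $-td_1/d_2$. By \eqref{e:Phi},
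\[
-\ord_v\Phi_m(j(A),j')=\sum_{d_1d_2=m}\max(td_1,a'd_2),
\]
provided that $td_1\neq a'd_2$ for every factorization. For $A=E/C_0$ we have $t=\ell a$, and for $A=E/C$ with $C\neq C_0$ we have $t=a/\ell$. Condition (3) on $\ell$ therefore gives
\[
-\ord_vg_{C_0}=s(m)\ell a,\qquad-\ord_vg_C=\begin{cases}s(m)a'&\text{if }a'>0,\\ s(m)a/\ell&\text{if }a'=0.\end{cases}
\]
Modulo $\ell-1$, we find $k\equiv s(m)(a'-a)$ if $a'>0$, and $k\equiv0$ if $a'=0$.
\end{proof}

\subsection{Places above $\ell$}

\begin{lemma}\label{l:ell}
Let $v\mid\ell$ have residue field $\F_v$. Then
\[
\beta_v=N_{\F_v/\F_\ell}\left(\frac{\Phi_m(j,j'^{\ell})}{\Phi_m(j^\ell,j')}\right).
\]
\end{lemma}

\begin{proof}
The numerator and the denominator are non-zero in $\F_v$ by condition (2) on $\ell$. All congruences below are modulo the maximal ideal of $\overline{K}_v$.

Assume that $E$ is ordinary at $v$, and let $C_0\in\mathcal P$ be the kernel of reduction. Then $j(E/C_0)\equiv j^\ell$, and $j(E/C)^\ell\equiv j$ for $C\neq C_0$. Hence all the $g_C$ are units, and
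\[
g_{C_0}\equiv\Phi_m(j^\ell,j'),\qquad\prod_{C\neq C_0}g_C\equiv\Phi_m(j,j'^\ell).
\]
In particular, $\beta_v$ depends only on the restrictions of the $\psi_C$ to inertia. Inertia acts by $\omega$ on $C_0$ and trivially on $E[\ell]/C_0$. These restrictions are thus $\omega$ for $C=C_0$ and $\omega^{-1}$ for $C\neq C_0$, so \eqref{e:beta} holds again. For a unit $u$ of $K_v$, we have $\omega(\rec_{K_v}u)=N_{\F_v/\F_\ell}(u)^{-1}$. The formula follows.

Assume now that $E$ is supersingular at $v$. Then $j^{\ell^2}\equiv j$ and $j(E/C)\equiv j^\ell$ for all $C$, so the $g_C$ are units. Since $K_v/\Q_\ell$ is unramified, inertia acts on $E[\ell]$ through a non-split Cartan subgroup \cite[Proposition 12]{Ser72}. An element of this subgroup which preserves a line is a scalar. Hence each $\psi_C$ is unramified and $\beta_v=1$. On the other hand, $\Phi_m(j,j'^\ell)\equiv\Phi_m(j^\ell,j')^\ell$, so the norm in the statement is also $1$.
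\end{proof}

\begin{proof}[Proof of Proposition \ref{p:recip}]
The ring homomorphisms $\mathcal O_K\to\overline\F_\ell$ are the maps $x\mapsto\tau x\bmod\fL$ with $\tau\in\mathcal G$, and $(\tau x)^\ell\equiv\sigma\tau x\pmod\fL$. Lemma \ref{l:ell} therefore gives
\[
\prod_{v\mid\ell}\beta_v\equiv\rho_m(\sigma)^{-1}\pmod\fL.
\]
By Lemma \ref{l:bad}, the places of bad reduction for $E$ contribute $\kappa(E,E')^{s(m)}$. We conclude by raising \eqref{e:artin} to the twelfth power and applying Lemma \ref{l:good}.
\end{proof}

\section{Independence of values of modular polynomials}\label{s:indep}

In this section we prove Theorem \ref{t:indep}. We use the notation of Section \ref{ss:series}, where the admissible point $P_i$ now represents the pair $(E_i,E_i')$.

\subsection{Cancellation of lattice vectors}

\begin{proposition}\label{p:cancel}
Assume that $|\Phi_m(\xi)|=1$ for all $m\geq1$. Then for every integer $n\neq0$ and every real number $\lambda$,
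\[
\sum_in_i\,\#\{v\in M:\ Q(v)=n,\ R_i^-(v)=\lambda\}=0.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{p:mod}, $H+b_0$ transforms with weight $2$. For $x\in\Q$ and $t,b,\eta>0$, put
\[
\vartheta_x(t,b)=\sum_in_i\theta_{P_i}(x+it,x+ib)=\sum_in_i\sum_{v\neq0}e(xQ(v))\,e^{-2\pi(tR_i^+(v)+bR_i^-(v))}
\]
and
\[
I_x(t,\eta)=\int_\eta^\infty\vartheta_x(t,b)\,\frac{db}{t+b}.
\]
By Lemma \ref{l:count} we may integrate term by term. Doing so shows that $H(x+it)=I_x(t,t)$.

\emph{Step 1: an identity at each cusp.} Fix $n\neq0$ and $t>0$. Implied constants may depend on $n$, $t$, $\xi$ and $\epsilon$. Let $c>|n|$ be a prime, and let $h,\bar h$ be integers with $h\bar h\equiv1\pmod c$. Put
\[
x=h/c,\qquad x'=-\bar h/c,\qquad t'=1/(c^2t).
\]
There is a matrix in $\Gamma$ with bottom row $(c,-h)$ which maps $x+ib$ to $x'+i/(c^2b)$ for all $b>0$. The modularity of $H+b_0$ gives
\[
I_{x'}(t',t')+c^2t^2I_x(t,t)=-b_0(1+c^2t^2).
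\]
By \eqref{e:theta}, we have $\vartheta_{x'}(t',1/(c^2b))=c^2tb\,\vartheta_x(t,b)$. The change of variable $b\mapsto1/(c^2b)$ then gives
\[
I_{x'}(t',t')-I_{x'}(t',1)=c^2t^2\bigl(I_x(t,c^{-2})-I_x(t,t)\bigr).
\]
Combining the two identities, we obtain
\begin{equation}\label{e:cusp}
I_x(t,c^{-2})=-(ct)^{-2}I_{x'}(t',1)-b_0\bigl(1+(ct)^{-2}\bigr).
\end{equation}

\emph{Step 2: averaging over $h$.} Multiply \eqref{e:cusp} by $c^{-1}e(-hn/c)$ and sum over $h\in(\Z/c)^\times$. The term involving $b_0$ contributes $O(1/c)$. In $I_{x'}(t',1)$, the vector $v$ acquires the Kloosterman sum $\sum_he(-(hn+\bar hQ(v))/c)$. By Weil's bound, this has absolute value at most $2\sqrt c$. Hence the first term on the right contributes
\[
\ll c^{-5/2}\sum_i\sum_{v\neq0}e^{-2\pi R_i^+(v)/(c^2t)}\,\mathcal E\bigl(2\pi R_i^-(v)\bigr)\ll c^{-1/2+\epsilon}.
\]
For the last step, we use Lemma \ref{l:count}(1) for the vectors with $R_i^-(v)\geq1$, and both parts of that lemma for the others. To describe the left side, set
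\[
w_{i,c}(v)=e^{-2\pi tR_i^+(v)}\int_{c^{-2}}^\infty e^{-2\pi bR_i^-(v)}\,\frac{db}{t+b}.
\]
We have shown that
\begin{equation}\label{e:avg}
\sum_in_i\sum_{Q(v)\equiv n\ (\mathrm{mod}\ c)}w_{i,c}(v)-\frac1c\sum_in_i\sum_{v\neq0}w_{i,c}(v)\ll c^{-1/2+\epsilon}.
\end{equation}

\emph{Step 3: averaging over $c$.} The weights $w_{i,c}(v)$ are positive and increase with the real parameter $c$. They satisfy
\[
w_{i,c}(v)\leq e^{-2\pi tR_i^+(v)}\min\left(\frac{e^{-2\pi R_i^-(v)/c^2}}{2\pi tR_i^-(v)},\ \log\Bigl(1+\frac1{2\pi tR_i^-(v)}\Bigr)\right).
\]
Splitting the values of $R_i^-$ into dyadic ranges and using Lemma \ref{l:count}, we get
\begin{equation}\label{e:weights}
\sum_{v\neq0}w_{i,c}(v)\log(2+\|v\|_{P_i})\ll(\log c)^2.
\end{equation}
So the second term of \eqref{e:avg} tends to $0$ as $c\to\infty$.

If $Q(v)\neq n$, then $Q(v)-n$ has $O(\log(2+\|v\|_{P_i}))$ prime factors. By \eqref{e:weights}, summing over the primes $c\in[X,2X]$,
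\[
\sum_c\ \sum_i\sum_{\substack{Q(v)\equiv n\ (\mathrm{mod}\ c)\\ Q(v)\neq n}}w_{i,c}(v)\ll(\log X)^2.
\]
There are $\gg X/\log X$ such primes. Hence there is a sequence of primes $c\to\infty$ along which the vectors with $Q(v)\neq n$ contribute $o(1)$ to \eqref{e:avg}. If $Q(v)=n$, then $w_{i,c}(v)$ increases to $e^{-2\pi nt}\mathcal E(2\pi tR_i^-(v))$, and these limits are summable. Passing to the limit, we find
\[
\sum_in_i\sum_{Q(v)=n}\mathcal E\bigl(2\pi tR_i^-(v)\bigr)=0.
\]
This holds for all $t>0$. Differentiating in $t$ gives $\sum_in_i\sum_{Q(v)=n}e^{-2\pi tR_i^-(v)}=0$. The exponents $R_i^-(v)$ with $Q(v)=n$ form a closed discrete subset of $\R_{\geq0}$, so the proposition follows from the uniqueness theorem for Dirichlet series.
\end{proof}

\subsection{Rigidity}
It remains to show that inequivalent points share few values of $(Q,R^-)$.

\begin{lemma}\label{l:algind}
Let $P=(z,z')$ be admissible. There exist $\alpha_1,\alpha_2\in\Aut(\C)$ such that the four quadratic forms $Q$, $R^-$, $\alpha_1(R^-)$ and $\alpha_2(R^-)$ are algebraically independent over $\C$. Here $\Aut(\C)$ acts on coefficients.
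\end{lemma}

\begin{proof}
It suffices to show that the last three forms are algebraically independent on the cone $Q=0$. For $v=\lambda\left(\begin{smallmatrix}x&-xx'\\1&-x'\end{smallmatrix}\right)$ we have $l_{z,z'}(v)=\lambda(x-z)(z'-x')$. So $\alpha(R^-)$ restricts to a non-zero multiple of $\lambda^2f_\alpha(x)g_\alpha(x')$, where
\[
f_\alpha(x)=(x-\alpha z)(x-\alpha\bar z),\qquad g_\alpha(x')=(x'-\alpha z')(x'-\alpha\bar z').
\]
Since $z$ and $z'$ are transcendental, we can choose $\alpha_2$ with $\alpha_2z'\notin\{z',\bar z'\}$, and then $\alpha_1$ with $\alpha_1z\notin\{z,\bar z,\alpha_2z,\alpha_2\bar z\}$. Put $F_k=f_{\alpha_k}/f_{\mathrm{id}}$ and $G_k=g_{\alpha_k}/g_{\mathrm{id}}$. We must show that $F_1(x)G_1(x')$ and $F_2(x)G_2(x')$ are algebraically independent. Their logarithmic Jacobian is
\[
\frac{F_1'}{F_1}(x)\,\frac{G_2'}{G_2}(x')-\frac{F_2'}{F_2}(x)\,\frac{G_1'}{G_1}(x').
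\]
As $G_2$ is not constant, the first term has a pole along $x=\alpha_1z$. The second term does not, so the Jacobian is non-zero.
\end{proof}

Densities of subsets of $M\simeq\Z^4$ are taken with respect to boxes centred at the origin.

\begin{proposition}\label{p:rigid}
Let $P_1$ and $P_2$ be admissible points which represent inequivalent pairs. Let $\mathcal A$ be the set of $v\in M$ for which there is $w\in M$ with $Q(w)=Q(v)$ and $R_2^-(w)=R_1^-(v)$. Then $\mathcal A$ has density zero.
\end{proposition}

\begin{proof}
Suppose that $\mathcal A$ has positive upper density. Choose a basis $\epsilon_1,\dots,\epsilon_k$ of the $\Q$-span of the coefficients of $R_1^-$ and $R_2^-$. Write $R_i^-=\sum_a\epsilon_aq_{i,a}$, where the $q_{i,a}$ are rational quadratic forms, and consider the morphisms over $\Q$
\[
q_i=(Q,q_{i,1},\dots,q_{i,k})\colon\A^4\longrightarrow\A^{k+1}.
\]
Then $\mathcal A=\{v\in M:q_1(v)\in q_2(M)\}$. Each conjugate of $R_i^-$ under $\Aut(\C)$ is a linear combination of the $q_{i,a}$. By Lemma \ref{l:algind}, both $q_1$ and $q_2$ have four-dimensional images.

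Let $Z=\{(v,w):q_1(v)=q_2(w)\}$. The points over which $q_2$ has an infinite fibre lie in a variety of dimension at most $3$. So the first projection $Z\to\A^4$ has finite generic fibre. Consider the $\Q$-irreducible components of $Z$ which do not map birationally onto $\A^4$. Their rational points project to a thin set, and a thin set has density zero \cite[Chapter 13]{Ser97}. It follows that there is a rational map $\varphi\colon\A^4\dashrightarrow\A^4$ over $\Q$ with $q_2\circ\varphi=q_1$, which takes values in $\Z^4$ on a set of positive upper density.

We claim that $\varphi$ is polynomial. Write one of its coordinates as $A/B$ with $A,B\in\Z[v_1,\dots,v_4]$ coprime, and suppose that $B$ involves $v_1$, say. The ideal $(A,B)$ contains a non-zero polynomial $D(v_2,v_3,v_4)$. If $A(v)/B(v)$ is an integer, then $B(v)$ divides $D(v_2,v_3,v_4)$. In a box of side $X$, discard the $O(X^2)$ triples $(v_2,v_3,v_4)$ at which $D$ or the leading coefficient of $B$ in $v_1$ vanishes. For each remaining triple, the divisor bound leaves $O(X^\epsilon)$ possibilities for $v_1$. So $A/B$ is integral on a set of density zero. This proves the claim.

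The identity $\|\varphi(v)\|_{P_2}=\|v\|_{P_1}$ now shows that $\varphi$ is linear. It is thus an isometry of $(M_2(\Q),\det)$, and has the form $v\mapsto gvh$ or $v\mapsto gv^*h$, where $g,h\in\mathrm{GL}_2(\Q)$ and $v^*$ is the adjugate of $v$. Since $R_2^-\circ\varphi=R_1^-$, the linear form $l_{z_2,z_2'}\circ\varphi$ is proportional to $l_{z_1,z_1'}$ or to $l_{\bar z_1,\bar z_1'}$. Now $l_{z,z'}(gvh)$ is proportional to $l_{g^{-1}z,hz'}(v)$, and $l_{z,z'}(v^*)=-l_{z',z}(v)$. Therefore $(g^{-1}z_2,hz_2')$ is equal, up to order, to $(z_1,z_1')$ or to $(\bar z_1,\bar z_1')$. The two pairs are then equivalent, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:indep}]
Let $\mathcal C$ be the set of indices in one equivalence class. Sum the identity of Proposition \ref{p:cancel} over those $(n,\lambda)$ with $n\neq0$ and $n+2\lambda\leq X$ which are not values of $(Q,R_k^-)$ on $M$ for any $k\notin\mathcal C$. Only the indices $i\in\mathcal C$ contribute. For such an index, we are counting the $v\in M$ with $\|v\|_{P_i}^2\leq X$, apart from the isotropic vectors and a set which has density zero by Proposition \ref{p:rigid}. This count is $(\delta+o(1))X^2$, where the constant $\delta>0$ does not depend on $i$. Letting $X\to\infty$, we get $\sum_{i\in\mathcal C}n_i=0$.
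\end{proof}

\section{Applications}\label{s:app}

\subsection{Elliptic curves over a given field}

\begin{proof}[Proof of Corollary \ref{c:fields}]
The hypothesis on the curves means that $k(E)=k(E')=K$. Suppose that $K$ is of dihedral type. Then the Galois group of its normal closure embeds in a product of copies of $\mathrm O(1)$ and $\mathrm O(2)$, so it is metabelian. If moreover $K$ is totally real, then complex conjugation acts trivially, only copies of $\mathrm O(1)$ occur, and $K$ is a compositum of quadratic fields. So in both cases of the corollary $K$ is not of dihedral type, and Theorem \ref{t:main} applies.
\end{proof}

If $K$ has prime degree, then $k(E)=K$ unless $E$ is a $\Q$-curve, that is, unless $E$ is isogenous to all its conjugates. For example, the corollary applies to any two elliptic curves over a totally real cubic field which are not $\Q$-curves.

\subsection{K3 surfaces}
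For Kummer surfaces of products, our results specify the size of the jump in \cite[Theorem 1.1]{Tay}.

\begin{corollary}
Let $E$ and $E'$ be non-isogenous elliptic curves over a number field which satisfy the hypothesis of Theorem \ref{t:main} or of Theorem \ref{t:bad}. Then the Kummer surface of $E\times E'$, which has geometric Picard rank $18$, has infinitely many reductions of geometric Picard rank exactly $20$.
\end{corollary}

\begin{proof}
At a place of odd residue characteristic where $E$ and $E'$ have good reduction, the Kummer surface reduces to the Kummer surface of the product of the reductions. Its geometric Picard rank is $18$ plus the rank of the group of geometric homomorphisms between the two reductions. At a place of $\NLo$, this group has rank $2$.
\end{proof}

\end{document}
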